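\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\CKh}{\mathit{CKh}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\infi}{\boldsymbol{\infty}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Surf}{Surf}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\sing}{sing}

\title{Khovanov homology and exotic families of surfaces}
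\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k\geq 0$, we construct a knot that bounds a $k$-sphere of smooth surfaces in the $4$-ball which can be contracted topologically but not smoothly. As a consequence, exotic families of diffeomorphisms occur in every degree on compact domains in $\RR^4$. The obstruction is a Khovanov-theoretic invariant of families. We obtain it by running, in all degrees, the argument that Sano used in low degrees to set up involutive Khovanov homology, and we compute it by hand from a symmetric pair of slice disks.
\end{abstract}

\section{Introduction}

An \emph{exotic pair} in $B^4$ consists of two smooth surfaces that are isotopic rel boundary topologically but not smoothly. Such pairs were constructed in \cite{JMZ,Hay}. They have since been detected by Khovanov homology \cite{HS} and by involutive theories \cite{DMS,San}, and infinite families of exotic disks are known \cite{GHKP}. These are all statements about $\pi_0$ of the space $\Surf(K)$ of smooth oriented surfaces in $B^4$ bounded by a knot $K$.

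In this paper we settle the corresponding existence problem for all the higher homotopy groups. In \cite{AR}, Auckly and Ruberman, extending \cite{Rub}, use families Seiberg--Witten invariants to find exotic families of diffeomorphisms and embeddings in every degree. Their ambient manifolds contain many copies of $S^2\times S^2$, which cannot be done inside a ball. For small manifolds, the work of Watanabe \cite{Wat} and of Budney and Gabai \cite{BG} gives nontrivial families in certain degrees, and contractible manifolds with exotic diffeomorphisms are given in \cite{KMT}. To our knowledge, no earlier construction in the $4$-ball covers all degrees.

\begin{definition}
A map $Y\colon S^k\to\Surf(K)$ is \emph{topologically trivial} if there are a surface $\Sigma_0$ and a continuous map $\gamma\colon D^{k+1}\to\Homeo_\partial(B^4)$ such that $Y(u)=\gamma_u(\Sigma_0)$ for all $u\in S^k$.
\end{definition}

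\begin{theorem}\label{thm:main}
For all $k\geq0$ and $g\geq\lfloor k/2\rfloor$, there are a knot $K$ and a family $Y\colon S^k\to\Surf(K)$ of connected genus $g$ surfaces that is topologically trivial but not null-homotopic. In fact $Y_*[S^k]\neq0$ in $H_k(\Surf(K);\FF_2)$.
\end{theorem}

Here $[S^0]$ is the sum of the two points, so the case $k=0$ is the known existence of exotic pairs. The case $k=1$, $g=0$ is an exotic loop of slice disks. The topological trivialization carries tubular neighborhoods along, which gives the following.

\begin{theorem}\label{thm:diff}
For every $j\geq0$, there is a compact smooth $4$-manifold $X\subset B^4$ for which
\[
\pi_j\Diff_\partial(X)\longrightarrow\pi_j\Homeo_\partial(X)
\]
is not injective. One may take $X$ to be the exterior of a surface of genus $\lfloor (j+1)/2\rfloor$.
\end{theorem}

Our method comes from Sano's involutive Khovanov homology \cite{San}. He measures the difference between a slice disk and its image under a strong inversion $\tau$ by the mapping cone of $1+\tau$. Invariance of this cone requires homotopies between homotopies. He gets them without computation, by observing that the tangles in a Reidemeister move have no essential self-maps of nonzero degree, which strengthens Bar-Natan's notion of a simple tangle \cite{BN05}. We show that this vanishing holds on small pieces of every member of a generic family of surfaces, in any number of parameters. It therefore supplies homotopies of all orders.

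\begin{theorem}\label{thm:inv}
For every oriented link $L$ there are homomorphisms
\[
\Phi\colon H_k(\Surf(L);\FF_2)\longrightarrow\Hom(\Kh^k(L;\FF_2),\FF_2),
\]
which for $k=0$ send a surface to its usual cobordism map.
\end{theorem}

A full homotopy-coherent functoriality of link homology has been conjectured; see \cite{MWW} and \cite[Conjecture 4.1]{Wed}. We do not assume it. The small part that we need is proved here.

To apply $\Phi$, we start from the two slice disks of $m(9_{46})$ exchanged by $\tau$. We show that their difference is still visible after Whitehead doubling and cabling. This extends to cables the state calculations of \cite{HS}, and the Whitehead doubling of disks is taken from \cite{GHKP}. We then turn a $(k-1)$-sphere of surfaces into a $k$-sphere by plumbing a knotted band. The two hemispheres come from the two ways of untying the band, and $\Phi$ changes by a connecting homomorphism. The principle that a family with two null-homotopies yields a family of one more dimension is also behind \cite{Rub,AR}.

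We do not know the orders of our classes, since we work mod $2$. We also do not know whether Theorem~\ref{thm:main} holds with $g=0$ for $k\geq2$.

\medskip\noindent\textbf{Organization.}
In Section~\ref{sec:families}, we construct $\Phi$ for tangle cobordisms and prove Theorem~\ref{thm:inv}. In Section~\ref{sec:pair}, we study cables of the symmetric pair. In Section~\ref{sec:susp}, we construct the spheres and compute their invariants. Theorems~\ref{thm:main} and \ref{thm:diff} are proved in Section~\ref{sec:main}.

\section{Khovanov homology for families}\label{sec:families}

All coefficients are in $\FF=\FF_2$. A tangle is given by an oriented diagram $T$ in a rectangle of the $xy$-plane, and lies close to the plane $z=0$. Let $[T]$ be its complex in Bar-Natan's category of dotted cobordisms, in which two dots on one component give zero \cite{BN05}. Circles in a resolution are labeled $1$ or $X$ as usual. We use two standard facts.
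\begin{itemize}
\item[(K1)] A tangle cobordism $\Sigma$ induces a chain map $F_\Sigma$, whose homotopy class depends only on the isotopy class of $\Sigma$ rel boundary. These maps respect composition and planar operations \cite[Theorem 4]{BN05}.
\item[(K2)] Bending gives an isomorphism $\Hom([T_0],[T_1])\cong\CKh(\overline{T}_0\cup T_1)$ preserving the homological grading, where $\overline{T}_0$ is the reversed mirror (cf.\ \cite{CMW}).
\end{itemize}
By (K2) we have the following form of simplicity.

\begin{lemma}\label{lem:simple}
If $\overline T_0\cup T_1$ is an unlink, then $\Hom([T_0],[T_1])$ has homology only in degree $0$. \qed
\end{lemma}

\subsection{Statement}

For tangles $T,T'$ with the same oriented endpoints, let $\cS(T,T')$ be the space of smooth oriented cobordisms from $T$ to $T'$, with the $C^\infty$ topology. They lie in $(\text{rectangle})\times\RR_z\times[0,a]_t$ and are products over a fixed collar of the boundary. The homotopy type does not depend on $a$.

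Cobordisms are composed by stacking. A \emph{planar operation} places several rectangles side by side, using translations and right-angle rotations, and joins their endpoints by fixed crossingless arcs. We also allow reversal of all orientations. These operations act on singular chains by the shuffle product. We write $1$ for a product cobordism, and we suppress planar isotopies of crossingless tangles.

\begin{proposition}\label{prop:K}
There are chain complexes $\cK(T,T')$ and chain maps
\[
C_*(\cS(T,T'))\xleftarrow{\ \eps\ }\cK(T,T')\xrightarrow{\ \Phi\ }\Hom^{-*}([T],[T'])
\]
with the following properties.
\begin{enumerate}
\item $\eps$ is a quasi-isomorphism.
\item Composition and planar operations are defined on $\cK$, where they satisfy the associativity and interchange laws. Both $\eps$ and $\Phi$ preserve them.
\item If $\tilde\Sigma\in\cK_0$ represents the class of a point $\Sigma$, then $\Phi(\tilde\Sigma)\simeq F_\Sigma$. A product cobordism or a standard saddle lifts exactly along $\eps$, and its lift is sent by $\Phi$ to the identity or to the saddle, respectively.
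\end{enumerate}
\end{proposition}

The rest of this section proves the proposition.

\subsection{Boxes}

Let $\pi$ be the projection to the $(x,y,t)$-coordinates. Call a point $p$ of the base \emph{singular} for $\Sigma$ in any of the following cases:
\begin{itemize}
\item[(s1)] a point of $\Sigma$ over $p$ is a critical point of $t$;
\item[(s2)] $\partial_z$ is tangent to $\Sigma$ at a point over $p$;
\item[(s3)] neither of these holds, and there are two points over $p$ at which the projected level curves are tangent to each other;
\item[(s4)] there are at least three points over $p$.
\end{itemize}
Being nonsingular is an open condition on $(\Sigma,p)$. In particular the set $\sing\Sigma$ of singular points is compact. Away from it, the movie of $\Sigma$ is a planar isotopy.

\begin{definition}
$\Sigma$ is \emph{tame} if
\begin{itemize}
\item[(a)] $\pi|_\Sigma$ has finite fibers;
\item[(b)] $\ell(\sing\Sigma)$ is nowhere dense for every nonzero rational linear function $\ell$ of $(x,y,t)$;
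\item[(c)] only finitely many rational directions $e$ in the $xy$-plane have the property that $e$ and $\partial_z$ span a tangent plane of $\Sigma$.
\end{itemize}
\end{definition}

Tameness is preserved by composition and planar operations.

\begin{lemma}\label{lem:tame}
The inclusion $\cS^{\mathrm{tame}}(T,T')\subset\cS(T,T')$ is a weak equivalence.
\end{lemma}

\begin{proof}
Take a family over $D^n$ that is tame over $\partial D^n$. Over the open disk, perturb it to a smooth family satisfying the countably many multijet transversality conditions below. Let the size of the perturbation tend to zero at $\partial D^n$.

Conditions (s1)--(s4) involve $1,1,2,3$ points of the surface, and have codimension $2,2,4,6$ in the space of multi-$1$-jets. So the existence of a singular point with a prescribed value of $\ell$ has codimension one in the parameter. Distinct values of $\ell$ involve distinct points of the surface. Hence, for each $\ell$, no member of the perturbed family has singular points at $n+1$ distinct rational values of $\ell$. As $\ell(\sing\Sigma)$ is compact, (b) follows.

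Likewise, the condition in (c) has codimension two for each $e$, so it holds for at most $n$ rational directions. Finally, a fiber with $m$ points has codimension $3(m-1)-2m=m-3$, so fibers have at most $n+3$ points.
\end{proof}

A \emph{box} is a subset $\beta=\Pi\times[t_0,t_1]$ of the interior of the base, where $\Pi$ is a convex polygon. It is \emph{good} for $\Sigma$ if
\begin{itemize}
\item $\partial\beta$ contains no singular point;
\item for each $t\in[t_0,t_1]$, the diagram at time $t$ meets $\partial\Pi$ transversely, away from corners and crossings;
\item the link in which $\Sigma$ meets $\pi^{-1}(\partial\beta)$ is an unlink.
\end{itemize}
In this case $\Sigma$ restricts over $\beta$ to a cobordism $\Sigma_\beta\colon T_0^\beta\to T_1^\beta$, to which Lemma~\ref{lem:simple} applies.

A \emph{system} $\cB$ is a finite set of disjoint boxes. It is \emph{adapted} to $\Sigma$ if its boxes are good and their interiors cover $\sing\Sigma$. This is an open condition on $\Sigma$.

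\begin{lemma}\label{lem:small}
If $\Sigma$ is tame, then every neighborhood of $\sing\Sigma$ contains an adapted system.
\end{lemma}

\begin{proof}
By (c), choose rational linear coordinates $(u,v)$ on the plane such that no tangent plane of $\Sigma$ is spanned by $\partial_z$ together with $\partial_u$ or $\partial_v$. By (a), over a small neighborhood $N_p$ of a singular point $p$, the surface lies in finitely many small disks with disjoint ranges of $z$. Each disk is of one of the following types.
\begin{itemize}
\item[(i)] It is embedded by $\pi$.
\item[(ii)] It has no critical point of $t$, and $z$ is strictly monotone on its level curves.
\item[(iii)] It projects diffeomorphically onto a surface $V\subset\RR^3$ whose sections $\{z=\text{const}\}$ are arcs on which $u$ and $v$ are both strictly monotone.
\end{itemize}
Type (i) occurs when $\partial_z$ is not tangent at the center of the disk. When it is tangent, we get (ii) or (iii) according as the center is regular or critical for $t$.

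Let $\beta\subset N_p$ be a box satisfying the first two conditions for goodness, such that $\Pi$ is a $(u,v)$-rectangle in general position with respect to the surfaces $V$. We claim that $\beta$ is good. The link over $\partial\beta$ is the split union of the contributions of the disks, so we treat these separately.

In case (i), the contribution has a crossingless diagram on $\partial\beta$. In case (ii), it is the double of a tangle made of monotone arcs at disjoint heights, and hence an unlink. In case (iii), each section of $V$ meets $\Pi$ in a connected set. So $V\cap(\Pi\times\RR)$ consists of disks at disjoint heights. Extend these slightly in the $z$-direction, where necessary, to properly embedded disks $V_i$. The contribution lies on the disjoint spheres $\partial(V_i\times[t_0,t_1])$, and so it is again an unlink.

Now fix a time $t_*$. By (b) and Sard's theorem, there is an arbitrarily fine $(u,v)$-grid that misses the singular points and is in general position with respect to the diagram at time $t_*$. Take the cells containing singular points at that time, and shrink them slightly to make them disjoint. For all nearby times, these rectangles still contain the singular points and satisfy the transversality condition.

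By compactness and (b), we can cut the time interval at finitely many times carrying no singular point, so that one such set of rectangles works on each piece. Shortening the pieces slightly gives the required system.
\end{proof}

Write $\cB'\leq\cB$ if each box of $\cB'$ is a box of $\cB$ or lies in the interior of one. By Lemma~\ref{lem:small}, the systems adapted to a tame $\Sigma$ form a nonempty, downward directed poset. Its nerve is therefore contractible.

\subsection{Construction}

For a good box $\beta$, define a chain complex $A_\beta$ as follows. In degree $n>0$ it is $\Hom^{-n}([T^\beta_0],[T^\beta_1])$. In degree $0$ it consists of the pairs $(f,\lambda)$, where $\lambda\in\FF$ and $f$ is a chain map homotopic to $\lambda F_{\Sigma_\beta}$. The last differential is $f\mapsto(\partial f,0)$. By Lemma~\ref{lem:simple}, the augmentation $\lambda\colon A_\beta\to\FF$ is a quasi-isomorphism. This is the step that produces all the higher homotopies.

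For $\cB$ adapted to $\Sigma$, put
\[
A(\Sigma,\cB)=\bigotimes_{\beta\in\cB}A_\beta .
\]
The movie is a planar isotopy outside the boxes. So we can compose local morphisms, applying each at the final time of its box. This defines a chain map
\[
\mu\colon A(\Sigma,\cB)\to\Hom^{-*}([T],[T']).
\]
If $\cB'\leq\cB$ are both adapted, composing within each box of $\cB$ defines a map $A(\Sigma,\cB')\to A(\Sigma,\cB)$, by (K1). Along a path of surfaces to which $\cB$ stays adapted, the local diagrams move by planar isotopies. These identify the complexes $A(\Sigma,\cB)$, in a way that depends only on the homotopy class of the path. Both kinds of maps are transitive, commute with each other, and commute with $\mu$ and the augmentations.

\begin{proof}[Proof of Proposition~\ref{prop:K}]
Let $\mathcal N$ be the simplicial set whose $n$-simplices are pairs
\[
(f\colon\Delta^n\to\cS^{\mathrm{tame}}(T,T'),\ \cB_0\leq\dots\leq\cB_n),
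\]
with every $\cB_i$ adapted to every surface in the image of $f$. Attach to this simplex the complex $A(f(0),\cB_0)$. The maps above make this a coefficient system on $\mathcal N$. Let $\cK(T,T')$ be the total complex of chains with these coefficients.

Define $\Phi$ to be $\mu$ on $0$-simplices and zero on all others. Define $\eps$ by applying the augmentations and forgetting the systems. Both are chain maps.

The augmentations give a quasi-isomorphism $\cK\to C_*(\mathcal N)$. To compare $\mathcal N$ with $\cS^{\mathrm{tame}}$ we use \cite[Theorem A.3.1]{Lur}. It states that the homotopy colimit of a diagram of open subsets of a space is weakly equivalent to the space, provided that for each point the subcategory of indices whose open set contains it has contractible nerve. Apply this to the open sets on which all members of a chain $\cB_0\leq\dots\leq\cB_n$ are adapted. The homotopy colimit is $\mathcal N$. The subcategory at $\Sigma$ is the category of simplices of the nerve of the poset of systems adapted to $\Sigma$, which is contractible. With Lemma~\ref{lem:tame}, this proves (1).

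For (2), combine simplices by the shuffle product, take the union of the systems, and tensor the coefficients. The maps $\eps$ and $\Phi$ respect this by construction. Statement (3) follows from (K1). For a product cobordism use the empty system, and for a saddle use a single box.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Identify $B^4$ minus a boundary point with $\RR^3\times[0,\infty)$. Every compact family of surfaces bounded by $L$ can be compressed into a fixed rectangle and time interval, and made a product near $L$. So $\cS(L,\emptyset)\to\Surf(L)$ is a weak equivalence. Now apply $\Phi\eps^{-1}$ on homology.
\end{proof}

\section{Cables of a symmetric pair}\label{sec:pair}

\subsection{The through-strand complex}

Let $T$ have $n$ endpoints on the left and $n$ on the right. Write $T\odot T'$ for the tangle with $T'$ attached to the right of $T$, and use the same symbol for cobordisms and morphisms. Close up $T$ by $n$ parallel arcs. Let $Z(T)$ be the span of those generators of the Khovanov complex of the closure in which the $n$ arcs lie on $n$ different circles, all labeled $X$.

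A saddle that creates a turnback merges two of these circles, and so gives zero. A dot on one of them also gives zero. Hence $Z(T)$ is a subcomplex, and $Z$ is a functor on Bar-Natan's category. It only sees resolutions of $T$ consisting of $n$ through strands and closed circles. It follows that
\begin{equation}\label{eq:tensor}
Z(T\odot T')=Z(T)\otimes Z(T'),
\end{equation}
naturally in both variables. For a braid, $Z$ has dimension one. So if $T$ is isotopic to a braid, the homology of $Z(T)$ has dimension one.

Call a resolution of a diagram \emph{separated} if each $0$-smoothed crossing joins two different circles. Labeling all of its circles $X$ gives a cycle. A resolution of a diagram determines one of its blackboard cable, by smoothing all $n^2$ copies of a crossing in the same way. This replaces each circle by $n$ parallel circles, and it takes separated resolutions to separated resolutions.

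We will use the following gluing map. Suppose that a diagram $\Omega$ contains $n$ parallel strands, which lie on different circles of a separated resolution $\omega$. Replace these strands by $T$. Labeling the circles of $\omega$ by $X$ gives a chain map
\begin{equation}\label{eq:glue}
Z(T)\to\CKh(\Omega\cup T),\qquad \xi\mapsto\omega\cup\xi,
\end{equation}
which is natural in $T$.

For a long knot $J$, let $J^n$ be its $0$-framed $n$-cable. A concordance $D$ from $J$ to the trivial long knot has a cable $D^n$, which induces a functional $Z(D^n)\colon Z(J^n)\to\FF$. We may compute with any other framing. Indeed, a change of framing attaches a fixed braid, and by \eqref{eq:tensor} this only shifts degrees.

\subsection{The pretzel knot}

Let $P$ be the pretzel diagram of $m(9_{46})$, with three vertical columns of three crossings. The $0$-smoothing is horizontal in the outer columns and vertical in the middle column. Cut $P$ open along its outer bottom arc.

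Let $b$ be the flat band from the outer top arc to the top arc joining columns $2$ and $3$. After surgery along $b$, columns $1$ and $2$ cancel by three Reidemeister II moves. What remains is a circle, together with a long unknot with three kinks coming from column $3$. Capping the circle and removing the kinks gives a concordance $D_0$. The strong inversion $\tau$ about the middle column takes it to a concordance $D_0'$. This begins with the band $b'$ from the outer top arc to the top arc joining columns $1$ and $2$.

\begin{lemma}\label{lem:pretzel}
For every $n\geq1$, there is a cycle $z_n\in Z(P^n)$ with
\[
Z(D_0^n)(z_n)=1,\qquad Z(D_0'^{\,n})(z_n)=0 .
\]
\end{lemma}

\begin{proof}
Use the blackboard framing. Smooth columns $1$ and $2$ vertically and column $3$ horizontally. The closed-up diagram then has four circles: an outer circle containing the cut, a circle between columns $1$ and $2$, and two small circles in column $3$. The $0$-smoothed crossings are those of columns $2$ and $3$, and each joins different circles. Let $z_n$ be the cable of this separated resolution, with all labels $X$.

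The band $b'$ joins two different circles. So the first saddle of its cable kills $z_n$.

The band $b$ joins the outer circle to itself. So each of the $n$ saddles of its cable is a split, sending $X$ to $X\otimes X$. The cabled columns $1$ and $2$ now form a braid followed by its inverse, and our state is the identity resolution of this braid. Each Reidemeister II map acts on such a resolution by the identity. Capping off $n$ circles labeled $X$ gives the factor $1$.

We arrive at the all-$0$ resolution of the cabled three-kink diagram, with all labels $X$. This cycle lies in the lowest homological degree, so it is nonzero in homology. The rest of the concordance is an isotopy, and takes it to $1$.
\end{proof}

\subsection{The Whitehead double}

From now on, $4$-ended tangles are oriented inward at the upper left and lower right ends, and outward at the other two. Let $\zero$ be the crossingless tangle with two horizontal arcs, and $\infi$ the one with two vertical arcs. Let $N(T)$ be the closure of $T$ that joins the two upper ends and joins the two lower ends. Let $Q$ be the vertical column of two positive crossings. Its $0$-resolution is $\zero$ with a small circle between the two arcs.

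The knot $W=N(P^2\odot Q)$ is the positive untwisted Whitehead double of $P$. Cut it open along its top arc. Applying $D_0^2$ or $D_0'^{\,2}$, and then straightening the unknot $N(\zero\odot Q)$, gives concordances $D,D'$ from $W$ to the trivial long knot. These are the Whitehead doubles of $D_0$ and $D_0'$. Put
\[
E=W^2,\qquad d=D^2,\qquad d'=D'^{\,2},
\]
with the two strands oppositely oriented. Thus $d,d'\in\cS(E,\zero)$.

\begin{proposition}\label{prop:seed}
There is a cycle $z\in Z(E)$ with $Z(d)(z)=1$ and $Z(d')(z)=0$.
\end{proposition}

\begin{proof}
The all-$0$ resolution of $N(\zero\odot Q)$ is separated, and the two arcs of $\zero$ lie on different circles. Let $\Omega$ be the blackboard $2$-cable of this diagram and $\omega$ its all-$0$ resolution. Replacing the four strands of the cabled $\zero$ by $P^4$ gives a $2$-cable of $W$. Let $z=\omega\cup z_4$ as in \eqref{eq:glue}. The two strands at the cut lie on different circles labeled $X$, so $z$ is a cycle in $Z(E)$, up to the change of framing.

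By naturality and Lemma~\ref{lem:pretzel}, the first stage of $d'$ sends $z$ to $0$, and the first stage of $d$ sends it to $\omega$. The cycle $\omega$ lies in the lowest homological degree, so it is nonzero in homology. The second stage of $d$ is an isotopy.
\end{proof}

We may regard $D$ and $D'$ as slice disks in a $4$-ball. Their complements have fundamental group $\ZZ$ \cite[Proposition 2.1]{GHKP}. By Conway and Powell \cite{CP}, two slice disks for the same knot with this property are ambiently isotopic rel boundary, through homeomorphisms.

Let $h$ be a resulting homeomorphism with $h(D)=D'$. By uniqueness of normal bundles \cite[Section 9.3]{FQ}, we may assume that $h$ is the identity near the boundary and is a diffeomorphism between smooth tubular neighborhoods of the disks. Thicken $D$ inside this neighborhood to an embedding
\[
c\colon I^2\times[-1,1]\longrightarrow\RR^3\times[0,1],\qquad d=c(I^2\times\{\pm1\}),
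\]
which is a product near the boundary. The bottom edge of $I^2$ runs along the source, and the top edge along the target. The smooth embedding $c'=hc$ thickens $D'$, and we use it to define $d'$. Finally, the Alexander trick gives an isotopy $h_t$ from the identity to $h$ with support in a compact subset of the interior. Hence there is a collar of $\partial I^2$ over which $c=c'$ and the image misses the support of $h_t$.

\section{Suspension}\label{sec:susp}

\subsection{Capping the cable}

The difference between $d$ and $d'$ disappears when either end of the cable is capped. To iterate our construction, we need the two reasons for this to be compatible.

\begin{lemma}\label{lem:paths}
There are paths
\[
\eta\ \text{ in }\cS(\infi\odot E,\infi\odot\zero),\qquad
\eta'\ \text{ in }\cS(E\odot\infi,\zero\odot\infi),
\]
from $1\odot d$ to $1\odot d'$ and from $d\odot1$ to $d'\odot1$ respectively, such that $\eta\odot1$ and $1\odot\eta'$ are homotopic rel endpoints.

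Moreover, $\eta$ is a path $\eta_0$ followed by the reverse of $h\eta_0$. The map $h$ is a local diffeomorphism near the surfaces of $\eta_0$, and the last surface of $\eta_0$ misses the support of $h_t$.
\end{lemma}

\begin{proof}
In $\infi\odot E$, one arc of $\infi$ joins the two left ends of $E$. Extend $c$ and $c'$ as products up to this arc. For a region $U\subset I^2$, put
\[
c[U]=c\big(U\times\{\pm1\}\ \cup\ \partial'U\times[-1,1]\big),
\]
with corners rounded. Here $\partial'U$ is the part of $\partial U$ that is not on the top edge, the bottom edge, or an uncapped side. Apart from a product sheet for the other arc of $\infi$, the surface $1\odot d$ is $c[I^2]$.

Push the left edge of the square inward, until only a thin collar $U_R$ of the bottom, right and top edges is left. This gives a path $\eta_0$ from $c[I^2]$ to $c[U_R]=c'[U_R]$. Return to $c'[I^2]$ along the same regions, using $c'$. This defines $\eta$, with the stated properties. Define $\eta'$ in the same way, using the collar $U_L$ of the bottom, left and top edges.

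Now cap both ends. The regions that consist of the bottom and top collars together with one strip joining them form a contractible space. So the loop formed by $\eta\odot1$ and $1\odot\eta'$ is freely homotopic to the following loop. The strip sweeps from the left to the right under $c$, and then sweeps back under $c'$. Since $c=c'$ near $\partial I^2$, we can arrange that the two ends of the strip stay fixed, and that the two sweeps agree, as parametrized strips, at their ends.

In this loop, the surface consists of fixed pieces near the initial and final times, joined by a moving tube. The tube bounds a $1$-handle $I\times D^2$, neatly embedded in a $4$-ball that contains no other part of the surface. Thus the loop is induced by a loop of embeddings $I\times D^2\to D^4$ that are fixed near the ends.

This space of embeddings is equivalent to the space of framed arcs. The latter fibers over $\Emb_\partial(I,D^4)$ with fiber $\Omega SO(3)$. The base is simply connected \cite[Proposition 3.9]{Bud}, and $\pi_1\Omega SO(3)=\pi_2SO(3)=0$. Hence the loop is null-homotopic.
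\end{proof}

\subsection{The spheres}

Let $r$ be rotation through a right angle, followed by reversal of orientation. It exchanges $\zero$ and $\infi$. Let $S\colon\infi\to\zero$ be the saddle. Define
\[
T_0=E,\qquad T_k=rT_{k-1}\odot E .
\]
Then $N(T_k)$ bounds a linear plumbing of $k+1$ untwisted annuli, each tied into $W$.

\begin{proposition}\label{prop:spheres}
For each $k\geq0$ there is a map $Y_k\colon S^k\to\cS(T_k,\zero)$, given by \eqref{eq:Y} below when $k\geq 1$, such that $Y_k\odot1$ is null-homotopic in $\cS(T_k\odot\infi,\zero\odot\infi)$.
\end{proposition}

\begin{proof}
Let $Y_0$ be the pair $(d,d')$. The path $\eta'$ is the required null-homotopy.

Suppose that $Y=Y_{k-1}$ has been constructed, and put $T=T_{k-1}$. Let $S'\colon\zero\to\infi$ be the saddle. Sliding it to the initial time shows that $S'\circ Y$ is homotopic to $(Y\odot1)\circ(1\odot S')$, which is null-homotopic. Rotating, we obtain a map
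\[
G\colon D^k\to\cS(rT,\zero),\qquad G|_{\partial D^k}=S\circ1\circ rY .
\]
Here the time interval is divided into three parts. We let $d$, $d'$, $\eta$ and $\eta'$ take place during the middle part. For $\xi\in\cS(\infi\odot E,\infi\odot\zero)$, put
\[
\sigma(\xi,Y)=(S\odot1)\circ\xi\circ(rY\odot1).
\]
On $\partial D^k$ we have $G\odot d=\sigma(1\odot d,Y)$, and likewise for $d'$. So we may define $Y_k$ on $S^k=\partial(D^k\times I)$ by
\begin{equation}\label{eq:Y}
Y_k=\begin{cases}
G\odot d&\text{on }D^k\times\{0\},\\
\sigma(\eta,Y)&\text{on }\partial D^k\times I,\\
G\odot d'&\text{on }D^k\times\{1\}.
\end{cases}
\end{equation}
In $Y_k\odot1$, Lemma~\ref{lem:paths} allows us to replace $\eta\odot1$ by $1\odot\eta'$. The resulting sphere is the boundary of the family $G\odot\eta'$ over $D^k\times I$, and so it is null-homotopic.
\end{proof}

\subsection{Non-vanishing}

Choose a cycle in $\cK(T_k,\zero)$ representing $Y_{k*}[S^k]$, and let $y_k$ be its image under $\Phi$. It is a chain map $[T_k]\to\zero$ of degree $-k$, well defined up to homotopy.

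\begin{proposition}\label{prop:nonzero}
For each $k\geq0$, there is a cycle $\zeta_k\in Z(T_k)$ with $Z(y_k)(\zeta_k)=1$.
\end{proposition}

\begin{proof}
For $k=0$ we have $y_0\simeq F_d+F_{d'}$, so we may take $\zeta_0=z$ by Proposition~\ref{prop:seed}. Let $k\geq1$, and keep the notation of the previous proof.

\smallskip\noindent\textbf{Step 1.} We first express $y_k$ in terms of $G$. Put $e=d+d'$. By \eqref{eq:Y}, the class $Y_{k*}[S^k]$ is represented by the chain
\begin{equation}\label{eq:chain}
G\odot e+\sigma(\eta,Y).
\end{equation}
The pair $(G,Y)$ is a cycle in the mapping cone of $S\circ1\circ r(-)$, and $(\eta,e)$ is a cycle in the mapping cone of $1\odot(-)$.

The homology class of \eqref{eq:chain} depends only on the classes of these two pairs. Indeed, changing $G$ or $\eta$ by a boundary changes it by a boundary. Changing $(G,Y)$ by $(S\circ1\circ ra,\partial a)$ changes it by $\partial\sigma(\eta,a)$. Changing $(\eta,e)$ by $(1\odot a,\partial a)$ changes it by $\partial(G\odot a)$.

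By Proposition~\ref{prop:K}, $\eps$ induces isomorphisms on the homology of both cones. So we may lift both pairs to $\cK$ and form \eqref{eq:chain} there. Apply $\Phi$, and write $\Gamma$ for the image of the lift of $G$. The second term of \eqref{eq:chain} gives a morphism that factors through $[\infi\odot E]$, and $Z(\infi\odot E)=0$. Therefore
\begin{equation}\label{eq:two}
Z(y_k)=Z(\Gamma)\otimes\big(Z(d)+Z(d')\big),\qquad
\Gamma\circ\partial=S\circ ry_{k-1},
\end{equation}
for suitable representatives of the homotopy classes. Here $\partial$ is the differential of $[rT]$.

\smallskip\noindent\textbf{Step 2.} After delooping \cite{BN07}, a complex $M$ of $4$-ended tangles has the form $M=(\zero\otimes M_0)\oplus(\infi\otimes M_\infty)$, for vector spaces $M_0$ and $M_\infty$. For a morphism $f\colon M\to M'$, let
\[
f^{0}\colon M_0\to M_0',\qquad f^{\infty}\colon M_\infty\to M'_\infty,\qquad f^{S}\colon M_\infty\to M'_0
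\]
be the coefficients of $1_{\zero}$, $1_{\infi}$ and the undotted saddle $S$. Thus $Z(M)=M_0$ and $Z(f)=f^0$. All the basic cobordisms other than identities and undotted saddles have quantum degree at most $-2$, while a saddle has degree $-1$. Hence
\begin{equation}\label{eq:leibniz}
(gf)^S=g^0f^S+g^Sf^\infty .
\end{equation}

Take $M=[rT]$. Rotation identifies $Z(T)$ with $(M_\infty,\partial^\infty)$. So $\zeta=\zeta_{k-1}$ satisfies
\[
\partial^\infty\zeta=0,\qquad (ry_{k-1})^\infty\zeta=1 .
\]
Put $\zeta'=\partial^S\zeta\in Z(rT)$. Applying \eqref{eq:leibniz} to $\partial\partial=0$ gives $\partial^0\zeta'=0$, so $\zeta'$ is a cycle. Applying it to the second equation of \eqref{eq:two} gives
\[
\Gamma^0\zeta'=(\Gamma\partial)^S\zeta=(ry_{k-1})^\infty\zeta=1 .
\]
By \eqref{eq:tensor}, $\zeta_k=\zeta'\otimes z$ is a cycle in $Z(T_k)$. The first equation of \eqref{eq:two} and Proposition~\ref{prop:seed} give $Z(y_k)(\zeta_k)=1$.
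\end{proof}

\section{The main theorem}\label{sec:main}

\noindent\textbf{Theorem~\ref{thm:main}} (Restated)\textbf{.}
\emph{For all $k\geq0$ and $g\geq\lfloor k/2\rfloor$, there are a knot $K$ and a topologically trivial family $Y\colon S^k\to\Surf(K)$ of connected genus $g$ surfaces with $Y_*[S^k]\neq0$ in $H_k(\Surf(K);\FF_2)$.}

\begin{proof}
\textbf{The family.}
The tangle $T_k$ has no closed components. It connects its ends like $\zero$ for even $k$, and like $\infi$ for odd $k$. Let $Q'$ be $Q$ for even $k$ and $\zero$ for odd $k$, with $g-\lfloor k/2\rfloor$ positive trefoils tied into one strand. Then
\[
K=N(T_k\odot Q')
\]
is a knot.

Let $q\colon Q'\to\zero$ be the cobordism that smooths every crossing of $Q'$ according to the orientation, and then caps off the closed circles. Close up the family $Y_k\odot q$, and cap the two circles of $N(\zero)$ by disks. Call the resulting family $Y$.

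The closure of $Y_0$ consists of two disks. Each step of the induction attaches one band, and the first band joins the two disks. The clasp $Q$, when present, attaches one more band, which joins the two boundary components. Each trefoil adds one to the genus. So the surfaces of $Y$ are connected of genus $g$.

\smallskip\noindent\textbf{It is smoothly essential.}
The oriented resolution of $Q'$ is its all-$0$ resolution, and it is separated. With all labels $X$, it gives a cycle $\psi\in Z(Q')$. The band that smooths a positive crossing induces the projection to the $0$-resolution (see \cite{Pla}), so $Z(q)(\psi)=1$.

By \eqref{eq:glue}, $\zeta_k\otimes\psi$ defines a cycle in $\CKh(K)$. The two final caps send $X\otimes X$ to $1$. So Propositions~\ref{prop:K} and \ref{prop:nonzero} give
\[
\Phi(Y_*[S^k])(\zeta_k\otimes\psi)=1 .
\]
Hence $Y_*[S^k]\neq0$.

\smallskip\noindent\textbf{It is topologically trivial.}
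Let $h_t$ act in the $4$-ball where the last copy of $d$ takes place, and extend it by the identity to $B^4$. Let $\Lambda\colon D^k\to\Surf(K)$ be the half of $Y$ coming from $G\odot d$ and $\sigma(\eta_0,Y_{k-1})$. For $k=0$, it is the single surface coming from $d$.

By \eqref{eq:Y} and Lemma~\ref{lem:paths}, the other half is $h\Lambda$, and the surfaces $\Lambda(v)$ with $v\in\partial D^k$ miss the support of $h_t$. After inserting a constant collar between the two halves, we therefore have
\[
Y(v,t)=h_t(\Lambda(v))\qquad\text{for }(v,t)\in\partial(D^k\times I).
\]
By isotopy extension, $\Lambda(v)=f_v(\Sigma_0)$ for some surface $\Sigma_0$ and some map $f\colon D^k\to\Diff_\partial(B^4)$. Then $\gamma_{(v,t)}=h_tf_v$ is a topological trivialization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Put $k=j+1$ and $g=\lfloor k/2\rfloor$, and keep the notation above. Choose a closed tubular neighborhood $\nu$ of $\Sigma_0$ so thin that $hf_v|_\nu$ is a smooth embedding for all $v$, and $f_v(\nu)$ misses the support of $h_t$ for $v\in\partial D^k$. Let $X$ be the exterior of $\nu$.

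The two families $f_v|_\nu$ and $hf_v|_\nu$ glue to a $k$-sphere $\tilde Y$ in $\Emb_\partial(\nu,B^4)$. Its image in $\Surf(K)$ is homotopic to $Y$, so $\tilde Y$ is essential. Consider the restriction fibration
\[
\Diff_\partial(X)\longrightarrow\Diff_\partial(B^4)\longrightarrow\Emb_\partial(\nu,B^4).
\]
A compact family in $\Diff_\partial(B^4)$ can be deformed to have support in a small ball inside $X$. So the second map is zero on $\pi_k$, and the connecting map sends $\tilde Y$ to a nonzero class $\alpha\in\pi_j\Diff_\partial(X)$.

Choose a base point $v_0\in\partial D^k$, and a map $f'\colon D^k\to\Diff_\partial(B^4)$ with $f'_v|_\nu=hf_v|_\nu$ and $f'_{v_0}=f_{v_0}$. Up to inversion, $\alpha$ is represented on $\partial D^k$ by
\[
v\longmapsto f_v^{-1}f'_v=\big(f_v^{-1}hf_v\big)\big((hf_v)^{-1}f'_v\big).
\]
Both factors lie in $\Homeo_\partial(X)$. The first is contracted by $f_v^{-1}h_tf_v$, and the second extends over $D^k$. Hence $\alpha$ vanishes in $\pi_j\Homeo_\partial(X)$.
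\end{proof}

\end{document}
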